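\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Zero-cycles on products of curves with wild reduction over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

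\begin{abstract}
Colliot-Th\'el\`ene conjectured that the Albanese kernel of a smooth projective variety over a $p$-adic field is the direct sum of a finite group and a divisible group. For odd $p$ we prove this for every product of hyperelliptic curves, with any number of factors and no hypothesis on the reduction. More generally, for every $p$, we treat products of covers of the line whose monodromy has order prime to $p$. The conjecture of Raskind and Spiess on Somekawa $K$-groups follows for the Jacobians of such curves with a rational point. No regular model of the product is needed. The main step is to show that its Chow group of zero-cycles is generated by points of bounded degree.
\end{abstract}

\section{Introduction}

Let $K/\Q_p$ be a finite extension and let $X/K$ be a smooth, projective, geometrically integral variety. Write $A_0(X)\subset\CH_0(X)$ for the classes of degree zero, and $T(X)$ for the kernel of the Albanese map $A_0(X)\to\Alb_X(K)$. A conjecture of Colliot-Th\'el\`ene (\cite[1.4]{CT95}, see also \cite[Conj.~3.5.4]{RS}) predicts that
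\begin{equation}\label{conj}
T(X)\ \text{is the direct sum of a finite group and a divisible group.}
\end{equation}
The part of this statement which is prime to $p$ is a theorem of Saito and Sato (\cite{SS}, and \cite[Th.~0.2]{CT11} for arbitrary $X$).

Work on the $p$-part has concentrated on products of curves. Raskind and Spiess \cite{RS} proved (\ref{conj}) for products of pointed curves whose Jacobians have a mixture of good ordinary and split multiplicative reduction. For products of elliptic curves, Gazaki and Leal \cite{GL} allowed one supersingular factor, and evidence for two supersingular factors is given in \cite{DP}. Gazaki and Rathore \cite{GR} showed that, for surfaces, the validity of (\ref{conj}) over all finite extensions descends along dominant maps defined over $\overline K$. Their argument uses the finiteness of the $n$-torsion of $\CH_0$, which is known for surfaces.

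In higher dimension there are two difficulties. One is non-ordinary reduction. The other is wild ramification. If the curves become semistable only over an extension of degree divisible by $p$, then a transfer argument says nothing about $\CH_0(X)/p$. Moreover no regular model of the product is known in general. (For resolution of singularities in large characteristic see \cite{PS}; here $p$ is fixed and the dimension is arbitrary.) In this paper we deal with both difficulties for the following class of curves.

We call a smooth, projective, geometrically integral curve $C/K$ a \emph{$p'$-cover of the line} if there is a finite morphism $C\to\PP^1_K$ whose Galois closure, formed over some finite unramified extension of $K$, has degree prime to $p$. Examples are the covers of degree less than $p$, and the curves $y^n=f(x)$ with $p\nmid n$. There is no condition on the branch points.

\medskip
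\noindent\textbf{Theorem A}

{\it Let $X=X_1\times\dots\times X_r$, where each $X_i$ is either a $p'$-cover of the line, or a smooth, projective, geometrically integral variety with a proper strictly semistable model over $\cO_K$. Then $\CH_0(X)/N$ is finite for every $N\geq1$, and $T(X)$ is the direct sum of a finite group and a divisible group.

In particular this holds for every product of hyperelliptic and elliptic curves when $p$ is odd.}
\medskip

We deduce Theorem A from a statement about the Chow group itself.

\medskip
\noindent\textbf{Theorem B}

{\it For $X$ as in Theorem A, the group $\CH_0(X)$ is generated by the closed points of degree at most some constant depending on $X$.}
\medskip

Theorem A has the following consequences. The first is the conjecture of Raskind and Spiess for the Jacobians in question.

\medskip
\noindent\textbf{Theorem C}

{\it Let $C_1,\dots,C_r$ be smooth, projective, geometrically integral curves over $K$, with Jacobians $J_1,\dots,J_r$.
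\begin{itemize}
\item[(i)] If $r\geq2$ and each $C_i$ is a $p'$-cover of the line with a rational point, then the Somekawa group $K(K;J_1,\dots,J_r)$ is the direct sum of a finite group and a divisible group.
\item[(ii)] If each $C_i$ has genus between $2$ and $p-1$, then (\ref{conj}) holds for $C_1\times\dots\times C_r$ and for $J_1\times\dots\times J_r$.
\end{itemize}}

\begin{ex}
Let $p$ be odd, let $\pi$ be a uniformiser of $K$, and let $C_k$ be the curve $y^2=x^{p^k}-\pi$. If $C_k$ is semistable over $K'$, then the wild inertia group of $K'$ acts trivially on the $2$-torsion of its Jacobian. So $p^k$ divides the ramification index of $K'/K$. Theorem A applies to $C_{k_1}\times\dots\times C_{k_r}$ for all $r$ and all $k_i$, and to its product with any number of supersingular elliptic curves.
\end{ex}

\begin{rem}
We do not prove (\ref{conj}) in general, nor for all products of curves. The hypothesis on $X$ enters only through Proposition \ref{charts}. Everything else applies to any variety which satisfies the conclusion of that proposition.
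\end{rem}

Let us describe the method. A sequence of closed points with unbounded ramification has a limit, which is a point of $X$ over a large valued field. We do not know how to uniformise the corresponding valuation. Instead we move each coordinate to a generic point of the smallest disc around it that contains a branch point. The new coordinates generate an Abhyankar field, which can be uniformised, and the original point lies on a smooth scheme over the resulting regular ring. This lets us lower the ramification index of the given points by a rational equivalence. We then lower residue degrees using the Weil bounds. Finally, a Hartogs-type argument shows that every homomorphism $A_0(X)\to\Z_p$ is given by integrating a global $1$-form.

Several ingredients are borrowed. Lemma \ref{abh} follows the method of Knaf and Kuhlmann \cite{KK}; see also the appendix to \cite{Da}. The idea of passing a curve of polynomial complexity through a point of large degree, and then applying the Weil bounds, is Deligne's \cite{De,EK}. Moving zero-cycles to points transversal to a special fibre is familiar from \cite{SS,GLL}. Lemma \ref{locconst} is a variant of \cite[Lemme 1.8]{Wi}.

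In \S2 we construct regular rings through valued points of $X$. In \S3 we prove a moving lemma on arithmetic surfaces. Ramification indices are bounded in \S4.1 and residue degrees in \S4.2, which gives Theorem B. Theorems A and C are proved in \S5.

\section{Charts at valued points}

We normalise absolute values by $|p|=1/p$. A \emph{test field} is a complete valued extension $\Omega$ of $K$ with $|\Omega^*|=\mathbb R_{>0}$, whose residue field $\kappa$ has infinite transcendence degree over $\F_p$. We fix one and denote its valuation ring by $W$. The \emph{centre} on a ring mapping to $W$ is the preimage of the maximal ideal of $W$.

\begin{defi}
A \emph{chart} is a regular local ring $S$, essentially of finite type over $\Z_p$, with a local $\Z_p$-homomorphism $S\to W$, such that
\[
p=uz_1^{a_1}\cdots z_s^{a_s},\qquad u\in S^*,\quad a_i\geq1,
\]
where $z_1,\dots,z_s$ is part of a regular system of parameters. A point $x\in X(\Omega)$ \emph{has a chart} if it factors as
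\[
\Spec\Omega\to\Spec S[1/p]\xrightarrow{\ \psi\ }X
\]
with $S$ a chart and $\psi$ an essentially smooth morphism of $\Q_p$-schemes.
\end{defi}

The map $S\to W$ need not be injective, and $\psi$ may have positive relative dimension. If $S$ is a chart, then so is the local ring of a smooth $S$-scheme at the centre of a $W$-point extending $S\to W$.

A finitely generated extension $F\subset\Omega$ of $\Q_p$, with residue field $\widetilde F$, is called \emph{Abhyankar} if
\[
\operatorname{trdeg}(F/\Q_p)=\operatorname{trdeg}(\widetilde F/\F_p)+\dim_\Q(|F^*|\otimes\Q)-1.
\]
Then $|F^*|$ and $\widetilde F$ are finitely generated. By the generalised stability theorem \cite[Thm.~1.1]{Ku}, such a field is defectless: every finite extension of its henselisation has degree equal to the ramification index times the residue degree.

\begin{lem}\label{abh}
If $F\subset\Omega$ is Abhyankar, then every finite subset $Z$ of $F\cap W$ is contained in a chart $S\subset W$.
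\end{lem}

\begin{proof}
Choose $z_1,\dots,z_s\in F$ whose absolute values form a basis of $|F^*|$. Number them so that $|p|,|z_2|,\dots,|z_s|$ generate a subgroup of finite index $m$. Let $\tau$ be a tuple in $F$ lifting a separating transcendence basis of $\widetilde F/\F_p$. Then $F$ is finite over $E=\Q_p(\tau,z_2,\dots,z_s)$. Take henselisations inside $\Omega$, and let $F_0$ be the maximal unramified subextension of $F^h/E^h$. Its residue field is $\widetilde F$. Since $E$ is defectless, $1,z_1,\dots,z_1^{m-1}$ is a basis of $F^h/F_0$. The absolute values of these elements are distinct modulo $|F_0^*|$.

Let $M\subset F^*$ be the group generated by $p,z_1,\dots,z_s$, and let $M_0$ be the group generated by $p,z_2,\dots,z_s$. The kernel of $M\to|F^*|$ is generated by one element $u$, the quotient of $p$ by a monomial in the $z_i$.

The valuation ring of $E$ is a localisation of $\Z_p[\tau][M_0\cap W]$, and that of $F_0$ is ind-\'etale over it. Hence $F_0\cap W$ is a filtered union of local subrings $S_0$ which are dominated by $W$, are essentially of finite type over $\Z_p$, and have maximal ideal generated by finitely many elements of $M_0$. For $S_0$ large, $u$ and each non-zero element of $Z$ can be written as
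\begin{equation}\label{expand}
\epsilon_0\mu_0+\epsilon_1\mu_1+\dots+\epsilon_k\mu_k,\qquad \epsilon_j\in S_0^*,\quad \mu_j\in M,\quad 1\geq|\mu_0|>\dots>|\mu_k|.
\end{equation}
In the expansion of $u$ we can take $\mu_0=1$.

We now use Perron's lemma (see \cite[\S4]{KK}): a finitely generated ordered abelian group has a basis of positive elements in which finitely many given positive elements have non-negative coordinates. It gives a basis $w_1,\dots,w_s$ of the group generated by the $z_i$, with $|w_i|<1$, such that each of the following is a power of $u$ times a monomial in the $w_i$ with non-negative exponents: the prime $p$, the chosen generators of $\mathfrak m_{S_0}$, and all the elements $\mu_j$ occurring in (\ref{expand}).

The ring $S_1=S_0[w_1,\dots,w_s,u^{\pm1}]\subset W$ contains $Z$. Its ideal $(w_1,\dots,w_s)$ contains $\mathfrak m_{S_0}$, and $u$ is congruent modulo this ideal to a unit of $S_0$. So this ideal is maximal and is the centre. Let $S$ be the localisation of $S_1$ at it. Abhyankar's inequality bounds the rational rank of a valuation dominating $S$ by $\dim S$, so $\dim S\geq s$. Thus $S$ is regular with parameters $w_1,\dots,w_s$, and $p$ is a unit times a monomial in them.
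\end{proof}

\begin{lem}\label{tame}
Let $S$ be a chart and let $n$ be prime to $p$. There is a homomorphism of charts $S\to S'$, compatible with the maps to $W$, with the following property. Let $\mathcal D$ be a smooth $S$-scheme. Consider a finite \'etale cover of $\mathcal D[1/p]$ which is tamely ramified along $p=0$, with ramification indices dividing $n$. Then its base change to $S'$ extends to a finite \'etale cover of $\mathcal D_{S'}$.
\end{lem}

\begin{proof}
Consider the flat $S$-algebra
\[
S[\zeta_1,\dots,\zeta_s,v_1^{\pm1},\dots,v_s^{\pm1}]/(z_i-v_i\zeta_i^n)_{1\leq i\leq s}.
\]
It maps to $W$ because $|\Omega^*|$ is divisible. Let $S'$ be its local ring at the centre. In the ambient regular ring, the elements $z_i-v_i\zeta_i^n$ and $\zeta_i$ form part of a regular system of parameters. So $S'$ is a chart, with the $\zeta_i$ in place of the $z_i$. The map $\mathcal D_{S'}\to\mathcal D$ has ramification index $n$ along each component of $p=0$. We conclude by Abhyankar's lemma and purity of the branch locus \cite[Exp.~X, \S3]{SGA}.
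\end{proof}

\begin{prop}\label{charts}
Let $X$ be as in Theorem A. Then every point of $X(\Omega)$ has a chart.
\end{prop}

\begin{proof}
Let $x=(x_1,\dots,x_r)\in X(\Omega)$. We shall construct a chart $S'$, which is an $\cO_K$-algebra, and smooth $S'$-schemes $\mathcal U_i$, such that $\mathcal U_i[1/p]$ is open in $X_i\times_K\Spec S'[1/p]$ and $x_i$ extends to a $W$-point of $\mathcal U_i$. This suffices. Indeed $S'[1/p]$ is essentially smooth over $K$, so the local ring of $\mathcal U_1\times_{S'}\dots\times_{S'}\mathcal U_r$ at the centre is a chart for $x$.

\smallskip
{\it Step 1: data attached to each factor.} We omit the index $i$ from these data. There are three cases.
\begin{itemize}
\item[(a)] $X_i$ has a strictly semistable model. Then $x_i$ extends to a $W$-point of an open subset of the model which is smooth over $\cO_K[y_1,\dots,y_k]/(y_1\cdots y_k-\pi)$, where $\pi$ is a uniformiser of $K$. Let $\eta_j\in W$ be the value of $y_j$.
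\item[(b)] $X_i$ is a curve and $x_i$ is defined over a finite extension $K_i\subset\Omega$ of $K$. Then $x_i$ extends to a section of the smooth locus of a regular proper model over $\cO_{K_i}$.
\item[(c)] $X_i$ is a $p'$-cover of the line and $x_i$ is not algebraic over $K$. Choose the coordinate on $\PP^1$ so that the image $\xi$ of $x_i$ lies in $W$. Let $g\in\cO_K[T]$ be a non-zero polynomial vanishing at $0$ and at the finite branch points. Let $\alpha\in\overline K\subset\overline\Omega$ be a root of $g$ nearest to $\xi$. Choose $\rho_0\in W$ with $|\rho_0|=|\xi-\alpha|\neq0$.
\end{itemize}

{\it Step 2: moving to an Abhyankar field.} Let $F_1$ be the field generated over $\overline K$ by all the elements $\eta_j,\xi,\rho_0$. Its residue field has finite transcendence degree. So we can choose units $\gamma_j\in W$ for each factor of type (a), and units $\gamma,w\in W$ for each factor of type (c), whose residues taken all together are algebraically independent over $\widetilde{F_1}$. Put
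\[
\eta_j'=\gamma_j\eta_j,\qquad \rho=\gamma\rho_0,\qquad \xi'=\xi+\rho w.
\]
The residues of all the elements $\eta_j'/\eta_j$, $\rho/\rho_0$ and $(\xi'-\alpha)/\rho_0$ are again algebraically independent over $\widetilde{F_1}$. Hence the absolute value of a polynomial over $\overline K$ in the elements $\eta_j',\rho,\xi'-\alpha$ is the maximum of the absolute values of its terms. It follows that the field $F$ generated over $K$ by the $K_i$ and by all the $\eta_j',\rho,\xi'$ is Abhyankar.

In case (c), every root $\beta$ of $g$ satisfies $|\xi'-\beta|=|\xi-\beta|\geq|\rho|$. Therefore
\[
h(T)=\frac{g(\xi'-\rho T)}{g(\xi')}=\prod_\beta\Bigl(1-\frac{\rho T}{\xi'-\beta}\Bigr)
\]
has coefficients in $F\cap W$, and $h(w)=g(\xi)/g(\xi')$ is a unit of $W$.

By Lemma \ref{abh} there is a chart $S\subset W$ which contains $\cO_K$, the rings $\cO_{K_i}$, the elements $\eta_j',\rho,\xi'$, the units $\epsilon=\pi/(\eta_1'\cdots\eta_k')$ and the coefficients of the polynomials $h$. By including $p^c/\eta'_j$, $p^c/\rho$ and $p^c/g(\xi')$ for large $c$, we may assume that $\eta_j'$, $\rho$ and $g(\xi')$ are invertible in $S[1/p]$. Let $n$ be the product of the degrees of the Galois closures in the definition of the $p'$-covers. Let $S\to S'$ be given by Lemma \ref{tame}.

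\smallskip
{\it Step 3: the smooth models.} In case (a), pull back the given open set along
\[
\Spec S'[v_1,\dots,v_k]/(v_1\cdots v_k-\epsilon)\longrightarrow\Spec\cO_K[y_1,\dots,y_k]/(y_1\cdots y_k-\pi),
\]
where $y_j=\eta_j'v_j$. The source is smooth over $S'$, and over $S'[1/p]$ it is the base change of the target. The $W$-point is given by $v_j=\gamma_j^{-1}$. In case (b), take the base change of the smooth locus along $\cO_{K_i}\to S'$.

In case (c), let $\mathcal D=\Spec S[T,1/h]$. The function $\xi'-\rho T$ identifies $\mathcal D[1/p]$ with the complement of $g=0$ in $\A^1_{S[1/p]}$. So $X_i$ defines a finite \'etale cover of $\mathcal D[1/p]$. After an unramified extension of constants it is split by a Galois cover of degree dividing $n$, so Lemma \ref{tame} applies. Let $\mathcal U_i\to\mathcal D_{S'}$ be the resulting finite \'etale cover. The point $x_i$ lies over the $W$-point $T=w$, and therefore extends to $\mathcal U_i(W)$.
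\end{proof}

\section{Moving points on arithmetic surfaces}

By a \emph{relative curve} we mean an integral flat $\Z_p$-scheme of finite type and relative dimension one, with non-empty special fibre. Special fibres carry the subscript $s$. For a closed point $x$ of a variety over a finite extension of $\Q_p$, we write $e(x)$ for the ramification index of its residue field over $\Q_p$.

\begin{lem}\label{model}
A regular affine relative curve $\mathcal U$ is an open subscheme of a normal projective relative curve $\mathcal C$ such that $\mathcal U_s$ is dense in $\mathcal C_s$.
\end{lem}

\begin{proof}
Normalise a projective closure of $\mathcal U$, and contract the components of the special fibre which do not meet $\mathcal U$. Over a henselian discrete valuation ring any proper subset of the components can be contracted \cite[\S6.7, Prop.~4]{BLR}.
\end{proof}

Let $\mathcal C$ be a normal projective relative curve, and let $\Gamma$ be its reduced special fibre, with ideal sheaf $\mathcal I$. The powers of $\mathcal I$ induce a finite filtration of $\mathcal I/p\mathcal I$. Its graded pieces $\mathcal G_j$ are coherent sheaves on $\Gamma$. If $\mathcal C_s$ is reduced, the only non-zero one is $\cO_\Gamma$.

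\begin{lem}\label{move}
Let $\Sigma$ be a finite set of closed points at which both $\mathcal C$ and $\Gamma$ are regular. Suppose that
\begin{itemize}
\item[(i)] the points of $\Sigma$ generate $\Pic(\Gamma)$;
\item[(ii)] $H^1(\Gamma,\mathcal G_j\otimes\cO_\Gamma(\Sigma))=0$ for all $j$.
\end{itemize}
Then $\Pic(\mathcal C)$ is generated by the prime divisors which meet $\Gamma$ transversally at a point of $\Sigma$.
\end{lem}

\begin{proof}
Through each point of $\Sigma$ there is a prime divisor transversal to $\Gamma$. It meets $\Gamma$ nowhere else, because $\Z_p$ is henselian. So by (i) it is enough to consider a line bundle $\mathcal L$ with $\mathcal L|_\Gamma\cong\cO_\Gamma(\Sigma)$. By (ii) we have $H^1(\mathcal C,\mathcal{IL}/p\mathcal{IL})=0$. Hence $H^1(\mathcal C,\mathcal{IL})=0$ by Nakayama's lemma. The canonical section of $\cO_\Gamma(\Sigma)$ therefore lifts to a section of $\mathcal L$. Its divisor meets $\Gamma$ in the reduced scheme $\Sigma$, so it is a sum of prime divisors of the required kind.
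\end{proof}

\begin{cor}\label{mult}
Let $\mathcal U$ be a regular affine relative curve such that all components of $\mathcal U_s$ have multiplicity at most $a$. Let $x$ be a closed point of $\mathcal U_{\Q_p}$ which specialises to a point of $\mathcal U_s$. On the smooth completion of $\mathcal U_{\Q_p}$, the point $x$ is rationally equivalent to a combination of closed points $x'$ with $e(x')\leq a$.
\end{cor}

\begin{proof}
Take $\mathcal C$ as in Lemma \ref{model}. The closure of $x$ lies in $\mathcal U$, so it is a Cartier divisor. The group $\Pic(\Gamma)$ is finitely generated, and it is generated by the points of any dense open subset of the regular locus. Condition (ii) holds as soon as $\Sigma$ has enough points on every component. So Lemma \ref{move} applies to a large set $\Sigma\subset\mathcal U_s$. Finally, the generic point of a divisor transversal to a component of multiplicity $a'$ has ramification index $a'$.
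\end{proof}

\section{Generation by points of bounded degree}

In this section $X/K$ is any smooth, projective, geometrically integral variety. We often regard it as a $\Q_p$-scheme, which does not change $\CH_0(X)$.

\subsection{Bounding the ramification index}

We need a presentation of charts.

\begin{lem}\label{present}
Let $S$ be a chart, with $p=uz^a=uz_1^{a_1}\cdots z_s^{a_s}$. Then $S$ is a localisation of $\widetilde R/(p-uz^a)$, where $\widetilde R$ is \'etale over a polynomial ring $\Z_p[z_1,\dots,z_s,y_1,\dots,y_l]$ and $u\in\widetilde R^*$.
\end{lem}

\begin{proof}
The regular ring $S/(z)$ is essentially smooth over $\F_p$, so it has \'etale coordinates $y_1,\dots,y_l$. Lift them to $S$. Then $\Z_p[z,y]\to S$ is unramified. So $S$ is a quotient of a local essentially \'etale $\Z_p[z,y]$-algebra $\widetilde S$. The surjection $\widetilde S/(p,z)\to S/(z)$ is an isomorphism, since both rings are local and essentially \'etale over $\F_p[y]$. Lift $u$ to $\widetilde S$. The ring $\widetilde S/(p-uz^a)$ is regular of dimension $s+\dim S/(z)=\dim S$ and surjects onto $S$, so it equals $S$. Now spread out.
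\end{proof}

\begin{prop}\label{ram}
Suppose that every point of $X$ over every test field has a chart. Then $\CH_0(X)$ is generated by the closed points $x$ with $e(x)\leq e_0$, for some $e_0$.
\end{prop}

\begin{proof}
Suppose not. Then there are closed points $x_n$ with $e_n=e(x_n)\to\infty$, such that $[x_n]$ is not in the subgroup generated by the points of smaller ramification index. Let $L_n$ be the residue field of $x_n$. Write its ring of integers as $\cO_n=\Lambda_n[t_n]$, where $\Lambda_n$ is unramified over $\Z_p$ and $t_n$ is a uniformiser.

Fix a non-principal ultrafilter on $\mathbb N$. Limits, the symbol $o(e_n)$ and the words ``almost all'' refer to it. Sequences which agree for almost all $n$ are identified.

\smallskip
{\it Step 1: the limit point.} Let $V$ be the ring of sequences $f_n\in L_n$ with $\lim|f_n|\leq1$. Then $V[1/p]$ is the ring of bounded sequences. Both are localisations of the ultraproduct of the $\cO_n$, so they are henselian valuation rings. The residue field $\Omega$ of $V[1/p]$ is complete for the absolute value $\lim|f_n|$, and $V$ is the preimage of its valuation ring $W$. Since $e_n\to\infty$, we have $|\Omega^*|=\mathbb R_{>0}$. The residue field $\kappa$ of $W$ contains $\F_p[[t]]$, by $t\mapsto(t_n)$. So $\Omega$ is a test field.

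The sequence $(x_n)$ is a point of $X(V[1/p])$, since $X$ is proper. Let $(S,\psi)$ be a chart for its image in $X(\Omega)$. As $\psi$ is essentially smooth and $V[1/p]$ is henselian, $S[1/p]\to\Omega$ lifts to a map $S[1/p]\to V[1/p]$ lying over $(x_n)$. This lift sends $S$ into $V$. Choose $\widetilde R$ as in Lemma \ref{present}, localised so that $\psi$ is defined on $\Spec R[1/p]$, where $R=\widetilde R/(p-uz^a)$. We obtain a homomorphism
\[
\varphi=(\varphi_n):\widetilde R\to R\to V
\]
such that $\psi$ sends the $L_n$-point $\varphi_n$ to $x_n$ for almost all $n$.

\smallskip
{\it Step 2: deforming $\varphi_n$.} Choose $\delta>0$ with $|p|,|z_1|<p^{-3\delta}$ in $\Omega$, and put $m_n=\lfloor\delta e_n\rfloor$. Let $A_n$ be the henselisation of
\[
\Lambda_n[t,\zeta,q]/(p-t^{m_n}q)
\]
at $(t,\zeta,q)$. It is a regular local ring with parameters $t,\zeta,q$. For almost all $n$ there is a surjective local homomorphism
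\[
\theta_n:A_n\to\cO_n,\qquad t\mapsto t_n,\quad q\mapsto p/t_n^{m_n},\quad\zeta\mapsto\varphi_n(z_1)/t_n^{2m_n}.
\]

Let $\mathfrak A$ be the ring of sequences $f_n\in t^{-b_n}A_n$ with $b_n=o(e_n)$. Let $\mathfrak J$ be the ideal of sequences with $f_n\in t^{\lfloor\epsilon e_n\rfloor}A_n$ for some $\epsilon>0$. The maps $\theta_n$ give a homomorphism $\theta:\mathfrak A\to V$, which sends $\mathfrak J$ into the maximal ideal. The pair $(\mathfrak A,\mathfrak J)$ is henselian. Indeed this property depends only on the non-unital ring $\mathfrak J$ \cite[Tag 09XI]{St}, and $\mathfrak J$ is also a proper ideal of the ultraproduct of the henselian local rings $A_n$.

Let $\mathfrak A_0\subset\mathfrak A$ be the subring of sequences $f_n\in t^{-b_n}\Lambda_n[t]$ with $b_n=o(e_n)$. A non-zero element of $L_n$ has the form $t_n^bh(t_n)$, where $h\in\Lambda_n[t]$ has unit constant term. We call $t^bh(t)$ a \emph{standard lift} of it. It is a power of $t$ times a unit of $A_n$. In particular $\theta(\mathfrak A_0)=V$.

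If $f\in\mathfrak A_0$ maps to zero in $\kappa$, then $f\in\mathfrak J$. This follows from $\cO_n/p=\Lambda_n[t]/(p,t^{e_n})$ and $p\in t^{m_n}A_n$. Hence the inclusion of $\mathfrak A_0$ induces a section $\iota:\kappa\to\mathfrak A/\mathfrak J$ of $\mathfrak A/\mathfrak J\to\kappa$.

Define $\Z_p[z,y]\to\mathfrak A$ by sending $z_1$ to $(t^{2m_n}\zeta)$, and every other variable to a standard lift of its image under $\varphi$, with $0$ lifted to $0$. Modulo $\mathfrak J$ this agrees with $\widetilde R\to\kappa\xrightarrow{\iota}\mathfrak A/\mathfrak J$. As $\widetilde R$ is \'etale over $\Z_p[z,y]$, the two maps come from a homomorphism
\[
\sigma=(\sigma_n):\widetilde R\to\mathfrak A.
\]
The maps $\theta\sigma$ and $\varphi$ agree on $\Z_p[z,y]$ and modulo the maximal ideal of $V$. So $\theta\sigma=\varphi$.

\smallskip
{\it Step 3: a regular arithmetic surface through $x_n$.} The element $\sigma(u)$ is congruent modulo $\mathfrak J$ to a standard lift of the unit $\varphi(u)$ of $V$. Hence $\sigma_n(u)$ is $t^{b_n}$ times a unit of $A_n$, with $|b_n|=o(e_n)$. It follows that
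\[
\sigma_n(p-uz^a)=t^{m_n}q-\epsilon_nt^{e'_n}\zeta^{a_1},\qquad\epsilon_n\in A_n^*,\quad e_n'\geq2m_n+b_n>m_n
\]
for almost all $n$. Fix such an $n$ with $e_n>a_1$, and put
\[
B=A_n/(q-\epsilon_nt^{e_n'-m_n}\zeta^{a_1}).
\]
This is a regular local ring with parameters $t,\zeta$, in which $p=\epsilon_nt^{e_n'}\zeta^{a_1}$. Since $\varphi_n$ kills $p-uz^a$, the map $\theta_n$ factors through a surjection $B\to\cO_n$. Comparing valuations gives
\[
e_n=e_n'+a_1\ord_{t_n}\theta_n(\zeta)>e_n'.
\]
Moreover $\sigma_n$ induces $R\to B[1/t]$. So we have a morphism $\Spec B[1/p]\to X$ which sends the $L_n$-point $\theta_n$ to $x_n$.

The ring $B$ is the henselisation of a local ring essentially of finite type over $\Z_p$. So these data descend to a regular affine relative curve $\mathcal U$, whose special fibre has only the multiplicities $e_n'$ and $a_1$. It comes with a morphism $\mathcal U_{\Q_p}\to X$, and with a closed point of residue field $L_n$ which lies over $x_n$ and specialises into $\mathcal U_s$. Apply Corollary \ref{mult} and push forward to $X$. We find that $[x_n]$ is a combination of points of ramification index at most $\max(e_n',a_1)<e_n$. This is a contradiction.
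\end{proof}

\subsection{Bounding the residue degree}

From now on $\Lambda_n$ denotes the unramified extension of $\Z_p$ of degree $n$.

\begin{prop}\label{res}
For every $e\geq1$ there is a constant $c$ such that every closed point $x\in X$ with $e(x)=e$ is rationally equivalent to a combination of points of degree at most $c$.
\end{prop}

\begin{proof}
{\it Step 1: a smooth parameter space.} Let $H\subset\A^e_{\Q_p}$ be the space of separable monic polynomials of degree $e$, and let $H'\to H$ be the finite \'etale cover defined by a root. Let $P$ be the Weil restriction of $X\times_{\Q_p}H'$ along $H'\to H$. It is smooth and projective over $H$. A point $b\in P(L)$ consists of a polynomial $E\in H(L)$ and a morphism $\Spec L[t]/(E)\to X$. For $L/\Q_p$ finite, push-forward gives a class $\gamma(b)\in\CH_0(X)$. It is supported on points of degree at most $e[L:\Q_p]$.

Let $U\to P$ be a morphism from a smooth curve, with smooth completion $C$. Then $\gamma$ is induced on the closed points of $U$ by a homomorphism
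\begin{equation}\label{corr}
\Pic(C)\to\CH_0(X),
\end{equation}
namely pull-back to the completion of $U\times_HH'$ followed by push-forward.

The discriminant of an Eisenstein polynomial of degree $e$ over $\Lambda_n$ divides $p^k$, where $k$ depends only on $e$. So these polynomials are $\Lambda_n$-points of the affine model of $H$ whose coordinates are the coefficients and $p^k/\mathrm{disc}$. Extend $P$ to a projective scheme over this model and apply N\'eron's smoothening \cite[\S3.1, Thm.~3]{BLR}. We get a smooth $\Z_p$-scheme $\mathcal P$ of finite type, with generic fibre $P$, to which all $\Lambda_n[1/p]$-points over Eisenstein polynomials extend. Thus every $x$ with $e(x)=e$ has class $\gamma(b)$ for some $n$ and some $b\in\mathcal P(\Lambda_n)$. By induction on $n$, it suffices to prove the following.

\smallskip
{\it Claim.} For $n$ large, $\gamma(\mathcal P(\Lambda_n))$ lies in the subgroup generated by the sets $\gamma(\mathcal P(\Lambda_m))$ with $m<n$.

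\smallskip
{\it Step 2: a curve of small complexity.} Passing to a finite open cover, we may assume that $\mathcal P$ is the subscheme $\{h=0,\ g\neq0\}$ of $\A^{d+1}_{\Z_p}$, and that it is \'etale over $\A^d$ by the first $d$ coordinates. Implied constants below depend only on $p$, $g$ and $h$.

Let $b\in\mathcal P(\Lambda_n)$ and write $\Lambda_n=\Z_p[\vartheta]$. The image of $b$ in $\A^d$ is $\phi(\vartheta)$, where $\phi:\A^1_{\Z_p}\to\A^d_{\Z_p}$ is given by polynomials of degree less than $n$. Let $\mathcal U$ be the connected component of $\mathcal P\times_{\A^d}\A^1$ containing the divisor $(b,\vartheta)\cong\Spec\Lambda_n$. It is \'etale over $\A^1$. Take $\mathcal C\supset\mathcal U$ as in Lemma \ref{model}. Its special fibre $\Gamma$ is generically reduced, hence reduced because $\mathcal C$ is normal. Let $\widetilde\Gamma$ be the normalisation of $\Gamma$. It has at most $\deg h$ geometric components.

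Both fibres of $\mathcal U$ are open in plane curves of degree $O(n)$. So $h^1(\mathcal C_{\Q_p},\cO)=O(n^2)$, and by B\'ezout's theorem $\widetilde\Gamma\setminus\mathcal U_s$ has $O(n^2)$ geometric points. Put $\ell=\dim_{\F_p}\cO_{\widetilde\Gamma}/\cO_\Gamma$. Constancy of the Euler characteristic gives
\[
h^1(\widetilde\Gamma,\cO)+\ell=O(n^2).
\]
Let $\mathfrak f$ be the conductor. The ring $\cO_\Gamma/\mathfrak f$ acts faithfully on $\cO_{\widetilde\Gamma}/\cO_\Gamma$. So as a divisor on $\widetilde\Gamma$ the conductor has degree at most $\ell+\ell^2=O(n^4)$.

\smallskip
{\it Step 3: the Weil bounds.} Let $\Sigma$ be the set of closed points of $\mathcal U_s$ of degree less than $n$ over $\F_p$. We check the hypotheses of Lemma \ref{move} for $n$ large. Let $D$ be a component of $\widetilde\Gamma$, with field of constants $\F_q$, where $q=p^f$ and $f\leq\deg h$. Let $j$ be either of the two largest integers with $fj<n$. The number of points of $D(\F_{q^j})$ lying over $\Sigma$ is
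\begin{equation}\label{count}
q^j+O(n^2q^{j/2}).
\end{equation}
So the degree of $\Sigma$ on $D$ grows exponentially with $n$, and $H^1(\widetilde\Gamma,\cO(\Sigma-\mathfrak f))=0$. This group surjects onto $H^1(\Gamma,\cO(\Sigma))$, which gives (ii).

The group $\Pic(\Gamma)$ is a quotient of the product of the ray class groups $\Pic(D,\mathfrak f)$, which are finitely generated. For (i) it is therefore enough to show that a character $\chi$ of finite order of $\Pic(D,\mathfrak f)$ which is trivial on $\Sigma\cap D$ is trivial. Sum $\chi$ over the norms to $\F_q$ of the points of $D(\F_{q^j})$ outside $\mathfrak f$. By (\ref{count}) the sum is $q^j+O(n^2q^{j/2})$.

If $\chi$ is non-trivial in degree zero, Weil's theorem bounds the absolute value of this sum by $(2g_D-2+\deg\mathfrak f)q^{j/2}$, where $g_D$ is the genus of $D$ \cite[Ch.~9]{Ro}. This is $O(n^4q^{j/2})$, which is impossible for large $n$. Hence $\chi=\lambda^{\deg}$ for a root of unity $\lambda$. By (\ref{count}), $\lambda^j=1$ for two consecutive values of $j$. So $\chi$ is trivial.

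By Lemma \ref{move}, the divisor $(b,\vartheta)$ is linearly equivalent on $\mathcal C$ to a combination of divisors $\Spec\Lambda_m\subset\mathcal U$ with $m<n$. Applying (\ref{corr}) proves the Claim.
\end{proof}

{\it Proof of Theorem B.} Combine Propositions \ref{charts}, \ref{ram} and \ref{res}. \qed

\section{The Albanese kernel}

In this section $X/K$ is smooth, projective and geometrically integral, of dimension $d\geq2$. (For curves, $T(X)=0$ and there is nothing to prove.) Recall that for an abelian variety $J$ over a finite extension $L$ of $\Q_p$, the group $J(L)$ is the product of a finite group and a free $\Z_p$-module of finite rank. Recall also that any finite set of closed points of $X$ lies on a smooth, projective, geometrically connected curve in $X$ \cite{KA}.

\subsection{Local analysis of zero-cycles}

Let $L/K$ be finite and let $b\in X(L)$. By smoothening, $b$ extends to a section of a smooth $\cO_L$-scheme $\mathcal V$ whose generic fibre is open in $X_L$. After shrinking $\mathcal V$, choose an \'etale map $y:\mathcal V\to\A^d$ with $y(b)=0$. Each $v\in p\cO_L^d$ lifts to a unique point $b_v\in\mathcal V(\cO_L)$ with the same reduction as $b$.

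For $v\in p\cO_L^d$ and $w\in\cO_L^d$, pull $\mathcal V$ back along the line $\lambda\mapsto v+\lambda w$. The points $b_{v+\lambda w}$ with $\lambda\in p\cO_L$ lie on one connected component $\mathcal U_{v,w}$ of the pull-back. This is a smooth curve over $\cO_L$. Let $C_{v,w}\to X$ be the smooth completion of its generic fibre, and let $\mathcal J$ be the N\'eron model of the Jacobian of $C_{v,w}$. We shall use two facts.
\begin{itemize}
\item[(N1)] The Abel--Jacobi map based at $b_v$ extends to a morphism $\mathcal U_{v,w}\to\mathcal J$.
\item[(N2)] For $k\geq2$, the logarithm identifies the kernel of $\mathcal J(\cO_L)\to\mathcal J(\cO_L/p^k)$ with $p^k\Lie\mathcal J$.
\end{itemize}

\begin{lem}\label{locconst}
For $v\in p^3\cO_L^d$, the class $[b_v]-[b]\in\CH_0(X_L)$ is divisible by $pN$ for every $N$ prime to $p$.
\end{lem}

\begin{proof}
Take $w=v/p^3$. By (N1) and (N2), the class of $b_v-b$ on $C_{0,w}$ lies in $p^3\Lie\mathcal J=pN\cdot p^2\Lie\mathcal J$.
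\end{proof}

Now fix a homomorphism $\chi:\CH_0(X)\to\Z_p$. We also write $\chi$ for its composite with the push-forward $\CH_0(X_L)\to\CH_0(X)$, and we write $\Tr$ for $\Tr_{L/\Q_p}$.

Let $C/L$ be a smooth, projective, geometrically connected curve, and let $\phi:C\to X_L$ be a morphism. The group $A_0(C)$ has finite index in the group of $L$-points of the Jacobian, and every homomorphism $\Z_p\to\Z_p$ is $\Z_p$-linear. So there is a unique form $\omega_\phi\in H^0(C,\Omega^1)$ such that
\begin{equation}\label{integral}
\chi(\phi_*z)=\Tr\int_z\omega_\phi\qquad\text{for all }z\in A_0(C).
\end{equation}
Here $\int_z\omega=\langle\log z,\omega\rangle$ is the $p$-adic abelian integral. The logarithm takes norms to traces, so $\omega_\phi$ does not change when $L$ is enlarged. Thus $\omega_\phi$ is defined for all curves over $\overline K$, compatibly with the Galois action.

\begin{lem}\label{potential}
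For each $b\in X(\overline K)$ there is a formal function $F_b$ on $X_{\overline K}$ at $b$ with the following property. For every $\phi:C\to X_{\overline K}$ and every $c\in C(\overline K)$ above $b$, the expansion of $\omega_\phi$ at $c$ is $\phi^*dF_b$.
\end{lem}

\begin{proof}
Let $b\in X(L)$. With the notation above, put $f(v)=\chi([b_v]-[b])$. Let $\omega$ be the form attached to $C_{v,w}$, and let $\mathfrak d$ generate the different of $L/\Q_p$. Since $\chi$ takes values in $\Z_p$, (N2) shows that $p^2\mathfrak d\,\omega$ comes from an invariant form on $\mathcal J$. By (N1) it is then integral on $\mathcal U_{v,w}$. Hence
\begin{equation}\label{line}
f(v+\lambda w)=f(v)+\Tr\sum_{m\geq1}c_m(v,w)\frac{\lambda^m}{m}\qquad(\lambda\in p^2\cO_L),
\end{equation}
where $|c_m(v,w)|\leq M$ for a constant $M$ which depends only on $L$.

Identify $p^k\cO_L^d$ with $\Z_p^\nu$, where $\nu=d[L:\Q_p]$ and $k=2\nu+1$. Let $\Delta_1,\dots,\Delta_\nu$ be the difference operators. They have norm at most $1$. By (\ref{line}) we have $|\Delta_j^mf|\leq M|p|^{(k-1)m}$ everywhere, for $m\geq1$. Applying this to the largest entry of a multi-index $I\neq0$, we get
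\[
|\Delta^If(0)|\leq M|p|^{2|I|}.
\]
So $\Delta^If(0)/I!\to0$, and the Mahler expansion of $f$ is a convergent power series. Write $f=\sum f_m$, where $f_m$ is a homogeneous polynomial of degree $m$ on the $\Q_p$-vector space $L^d$.

By (\ref{line}), $f_m(\lambda w)=\Tr(c_m(0,w)\lambda^m/m)$. Write $f_m$ as a polynomial over $\overline\Q_p$ in the variables $\sigma(w_j)$, where $\sigma$ runs over the embeddings of $L$. Its component of multidegree $(m_\sigma)$ is multiplied by $\prod\sigma(\lambda)^{m_\sigma}$ when $w$ is multiplied by $\lambda$. These monomials in $\lambda$ are linearly independent. So only the components involving a single $\sigma$ can be non-zero, and they are Galois conjugate. Thus $f_m=\Tr F_m$, with $F_m\in L[y_1,\dots,y_d]$ homogeneous of degree $m$.

Put $F_b=\sum F_m$. If $\phi$ and $c$ are defined over $L$, then (\ref{integral}) shows that $\Tr\phi^*F_b$ and $\Tr\int_c\omega_\phi$ have the same Taylor series. Hence $\phi^*dF_b=\omega_\phi$. Finally $F_b$ is determined by the forms attached to the curves $C_{0,w}$, so it does not change when $L$ is enlarged.
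\end{proof}

\begin{prop}\label{hartogs}
Every homomorphism $\chi:A_0(X)\to\Z_p$ vanishes on $T(X)$.
\end{prop}

\begin{proof}
Since $\CH_0(X)\cong A_0(X)\oplus\Z$, we can extend $\chi$ to $\CH_0(X)$. For $x\in X(\overline K)$ let $\omega(x)$ be the value of $dF_x$ at $x$. By Lemma \ref{potential}, $\omega_\phi=\phi^*\omega$ pointwise for every $\phi$. We claim that $\omega$ is a regular $1$-form.

Work over $\overline K$. Fix a point $x$ and a second point $b\neq x$. In a sufficiently ample embedding choose $d$ general hyperplanes through $b$ and $x$. Any $d-1$ of them cut out a smooth connected curve $X\cap\Pi$, and the $d$ curves so obtained have independent tangents at $x$.

For one such linear space $\Pi$, choose a hyperplane $\Pi_0$ of $\Pi$ which contains $b$ but not $x$. Consider the linear spaces of the same dimension as $\Pi$ which contain $\Pi_0$. They are parametrised by $\PP^{d-1}$. Over an open neighbourhood $U$ of $\Pi$ they cut out a smooth projective family of connected curves $\varpi:\mathcal C\to U$, of genus $g$ say. It has a section given by $b$, and $\mathcal C\to X$ is an isomorphism over a neighbourhood of $x$.

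For $k\geq2g$, taking $k$-jets along the section makes $\varpi_*\Omega^1_{\mathcal C/U}$ a subbundle of the bundle of $k$-jets of relative forms. The pull-back of $dF_b$ defines a regular section of the latter bundle. By Lemma \ref{potential}, its value at each closed point of $U$ is the jet of the form attached to that fibre. So these forms fit together to a regular section of $\Omega^1_{\mathcal C/U}$. In other words, the contraction of $\omega$ with a local generator of the tangent bundle along the fibres is regular near $x$. The $d$ choices of $\Pi$ give a frame of the tangent bundle near $x$. This proves the claim.

The form $\omega$ is Galois invariant, so it comes from an invariant form on $\Alb_X$. Let $z\in A_0(X)$ be represented by a cycle on a smooth, geometrically connected curve in $X$. Then (\ref{integral}) gives
\[
\chi(z)=\Tr_{K/\Q_p}\langle\log\operatorname{alb}(z),\omega\rangle,
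\]
which vanishes if $z\in T(X)$.
\end{proof}

\subsection{Proofs of Theorems A and C}

An abelian group $T$ is the direct sum of a finite group and a divisible group if and only if the orders $|T/N|$ are bounded. For the non-trivial implication, choose $N_0$ with $|T/N_0|$ maximal. Then $N_0T$ is divisible, hence a direct summand.

\medskip
{\it Proof of Theorem A.} The field $K$ has finitely many extensions $L$ of bounded degree, and each $X(L)$ is compact. So by Theorem B and Lemma \ref{locconst}, there is one finite set $Z$ of closed points which generates $\CH_0(X)/pN$ for all $N$ prime to $p$. In particular $\CH_0(X)/N$ is finite for every $N\geq1$.

Enlarge $Z$ so that the degrees of its points generate $\deg\CH_0(X)$. Let $C\subset X$ be a smooth, geometrically connected curve containing $Z$. Then $A_0(C)\to A_0(X)/pN$ is surjective for all $N$ prime to $p$. Hence $A_0(X)/p$ is finite, and $|A_0(X)/N|$ is bounded for $N$ prime to $p$.

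The group $I=A_0(X)/T(X)$ embeds in $\Alb_X(K)$, so its torsion subgroup is finite. For every $N\geq1$ we have an exact sequence
\begin{equation}\label{seq}
I[N]\to T(X)/N\to A_0(X)/N.
\end{equation}
So $|T(X)/N|$ is bounded for $N$ prime to $p$.

The completion $\widehat A=\varprojlim A_0(X)/p^m$ is a finitely generated $\Z_p$-module. By Proposition \ref{hartogs}, the image of $T(X)$ in $\widehat A$ is killed by every linear form. So it lies in the finite torsion subgroup of $\widehat A$. By (\ref{seq}), $|T(X)/p^m|$ is bounded too. \qed

\medskip
{\it Proof of Theorem C.} (i) By \cite[Cor.~2.4.1]{RS}, the group $K(K;J_1,\dots,J_r)$ is a direct summand of $T(C_1\times\dots\times C_r)$. Apply Theorem A.

(ii) Let $Y$ be either of the two varieties. By \cite{SS} and \cite[Th.~0.2]{CT11}, $A_0(Y)$ is the direct sum of a finite group and a group divisible by all integers prime to $p$. In view of (\ref{seq}), it remains to bound $|T(Y)/p^m|$.

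Let $g_i$ be the genus of $C_i$. Since $p\nmid2g_i-2$, there is an extension $K'/K$ of degree prime to $p$ over which each $C_i$ has a rational point $P_i$. The linear system $|K_{C_i}-(g_i-2)P_i|$ contains a pencil, which gives a map to $\PP^1$ of degree at most $g_i<p$. So over $K'$ the curves $C_i$ are $p'$-covers of the line. The sum map $C_i^{g_i}\to J_i$ has degree $g_i!$, which is prime to $p$.

In both cases we obtain a variety $X/K'$ as in Theorem A, and a generically finite morphism $f:X\to Y$ of degree prime to $p$. The maps $f^*$ and $f_*$ preserve Albanese kernels, and $f_*f^*$ is multiplication by $\deg f$. Hence $|T(Y)/p^m|\leq|T(X)/p^m|$, which is bounded by Theorem A. \qed

\begin{thebibliography}{99}

\bibitem{Da} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek and R. Datta, \textit{Test ideals in mixed characteristic: a unified theory up to perturbation.} Preprint arXiv:2401.00615.

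\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \textit{N\'eron models.} Springer, Berlin, 1990.

\bibitem{CT95} J.-L. Colliot-Th\'el\`ene, \textit{L'arithm\'etique du groupe de Chow des z\'ero-cycles.} J. Th\'eor. Nombres Bordeaux {\bf 7} (1995), 51--73.

\bibitem{CT11} J.-L. Colliot-Th\'el\`ene, \textit{Groupe de Chow des z\'ero-cycles sur les vari\'et\'es $p$-adiques.} S\'eminaire Bourbaki, Exp. 1012, Ast\'erisque {\bf 339} (2011), 1--30.

\bibitem{DP} A. De Las Pe\~nas Casta\~no, \textit{Zero cycles on products of elliptic curves over local fields with supersingular reduction.} Preprint arXiv:2512.00568.

\bibitem{De} P. Deligne, \textit{Finitude de l'extension de $\Q$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie.} Mosc. Math. J. {\bf 12} (2012), 497--514.

\bibitem{EK} H. Esnault and M. Kerz, \textit{A finiteness theorem for Galois representations of function fields over finite fields (after Deligne).} Acta Math. Vietnam. {\bf 37} (2012), 531--562.

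\bibitem{GLL} O. Gabber, Q. Liu and D. Lorenzini, \textit{The index of an algebraic variety.} Invent. Math. {\bf 192} (2013), 567--626.

\bibitem{GL} E. Gazaki and I. Leal, \textit{Zero-cycles on a product of elliptic curves over a $p$-adic field.} Int. Math. Res. Not. (2022); arXiv:1802.03823.

\bibitem{GR} E. Gazaki and J. Rathore, \textit{Zero-cycles on quasi-projective surfaces over $p$-adic fields.} Preprint arXiv:2507.20076.

\bibitem{SGA} A. Grothendieck, \textit{Rev\^etements \'etales et groupe fondamental (SGA 1).} Lecture Notes in Math. 224, Springer, 1971.

\bibitem{KA} S. Kleiman and A. Altman, \textit{Bertini theorems for hypersurface sections containing a subscheme.} Comm. Algebra {\bf 7} (1979), 775--790.

\bibitem{KK} H. Knaf and F.-V. Kuhlmann, \textit{Abhyankar places admit local uniformization in any characteristic.} Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 38} (2005), 833--846.

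\bibitem{Ku} F.-V. Kuhlmann, \textit{Elimination of ramification I: the generalized stability theorem.} Trans. Amer. Math. Soc. {\bf 362} (2010), 5697--5727.

\bibitem{PS} A. Perry and S. Schreieder, \textit{Resolution of singularities in large characteristic.} In: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem{RS} W. Raskind and M. Spiess, \textit{Milnor $K$-groups and zero-cycles on products of curves over $p$-adic fields.} Compositio Math. {\bf 121} (2000), 1--33.

\bibitem{Ro} M. Rosen, \textit{Number theory in function fields.} Graduate Texts in Mathematics 210, Springer, New York, 2002.

\bibitem{SS} S. Saito and K. Sato, \textit{A finiteness theorem for zero-cycles over $p$-adic fields.} Ann. of Math. (2) {\bf 172} (2010), 1593--1639.

\bibitem{St} The Stacks Project Authors, \textit{The Stacks Project.}

\bibitem{Wi} O. Wittenberg, \textit{Z\'ero-cycles sur les fibrations au-dessus d'une courbe de genre quelconque.} Duke Math. J. {\bf 161} (2012), 2113--2166.

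\end{thebibliography}

\end{document}
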